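\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\fg}{\operatorname{fib.gen}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\title[Fibering genus of hypersurfaces]{Quadratic growth of the fibering genus of very general hypersurfaces}
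\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The {\em fibering genus} of a variety is the least $g$ for which it is birational to a fibration in curves of genus $g$. For a hypersurface of degree $d$ and dimension $n$, plane sections give the upper bound $(d-1)(d-2)/2$. We prove that for a very general complex hypersurface this bound has the correct order of growth in every dimension: the fibering genus is at least $(\frac18-o(1))d^2$ uniformly in $n$, and it is asymptotic to $d^2/2$ when $\log n=o(d)$. In particular, a very general hypersurface of degree at least $11$ and any dimension $n\geq 2$ has no fibration in curves of genus at most $5$. The proof degenerates to quasilinear hypersurfaces in characteristic $p$, and controls singular and non-reduced fibers through the foliation that they define.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

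In what follows, $X\subset\PP^{n+1}_{\CC}$ is a very general hypersurface of degree $d$ and dimension $n\geq 2$. It is enough that the coefficients of its equation be algebraically independent over $\QQ$. The letter $p$ always denotes a prime with $p\geq 5$.

\subsection{Fibrations in curves and their genus}

Let $F$ be a finitely generated field over an algebraically closed field $\kk$. A {\em fibration} of $F$ is an intermediate field $L$ which is algebraically closed in $F$ and satisfies $\trdeg(F/L)=1$. Its {\em genus} is $\dim_L H^1(C,\cO_C)$, where $C$ is the regular projective curve over $L$ with function field $F$. The {\em fibering genus} $\fg(F)$ is the least genus of a fibration of $F$. For the function field of $X$ we write $\fg(X)$. This is the least genus of the general fiber of a rational fibration $X\dashrightarrow B$ in curves.

The invariant was studied for surfaces by Konno \cite{Kon08} and Ein--Lazarsfeld \cite{EL20}, and for hyper-K\"ahler manifolds by Voisin \cite{Voi22}. Projecting from a general line fibers $X$ in plane curves of degree $d$, so that
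\begin{equation}\label{eq:upper}
\fg(X)\leq \frac{(d-1)(d-2)}{2}.
\end{equation}
For $n=2$, Konno showed that projections from lines are optimal. When $n$ is large, $X$ is covered by lines, and the question is whether any family of curves of small genus can sweep it out birationally. We prove:

\begin{thm}\label{thm:main}
Suppose that one of the following holds:
\begin{enumerate}
\item $d\geq 2p+1$;
\item $d\geq p+2\lceil\log_2 n\rceil+2$.
\end{enumerate}
Then
\[
\fg(X)\geq\frac{(p-1)(p-2)}{2}.
\]
\end{thm}

The proof is completed in Section \ref{ss:proof}. Condition (1) does not involve the dimension. Together with \eqref{eq:upper} and the prime number theorem, it determines the order of growth of $\fg(X)$, and condition (2) gives the leading constant in a large range.

\begin{corollary}\label{cor:growth}
\leavevmode
\begin{enumerate}
\item For every $\epsilon>0$ there is $d_0$ such that, for all $d\geq d_0$ and all $n\geq 2$,
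\[
\Big(\frac18-\epsilon\Big)d^2\leq\fg(X)\leq\frac12d^2.
\]
\item If $d\to\infty$ and $(\log n)/d\to 0$, then $\fg(X)\sim d^2/2$.
\item If $d\geq 11$, then $\fg(X)\geq 6$ for all $n\geq 2$. In particular, $X$ is not birational to a genus one fibration.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not determine the exact value of $\fg(X)$. When $n$ is exponentially large in $d$, a gap remains between the lower and upper constants; see Remark \ref{rem:sharp}.
\end{remark}

\subsection{The Fano range}

Koll\'ar proved that $X$ is not birational to a conic bundle when $d\geq 3\lceil (n+3)/4\rceil$, see \cite{Kol95} and \cite[V.5.14]{Kol96}. The closest work to ours is that of Chen--Church--Ji--Stapleton \cite{CCJS23}, who extended his method to higher genus. For $n\geq 3$ they exclude genus one fibrations when $d\geq 5\lceil (n+3)/6\rceil$, and they show that
\[
\fg(X)\geq\tfrac15\sqrt{n+2}-1\qquad\text{if}\quad d\geq n+2-\tfrac14\sqrt{n+2}.
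\]
For $d\geq n+2$ they record the bound $2(d-n)-3$, which they suspect to be far from optimal. All of these statements require $d$ to grow at least linearly with $n$. For comparison, when $d=n+1$, Corollary \ref{cor:growth} replaces a bound of order $\sqrt n$ by the asymptotic value $n^2/2$.

\begin{remark}
A fibration of genus $g\geq2$ gives a map of degree at most $2g-2$ to a ruled variety. Thus lower bounds for such degrees, as in \cite{CS20}, also bound the genus. Since $X$ maps to $\PP^n$ with degree $d-1$, this route can give at most a linear bound in $d$.

Dimension-free results on stable irrationality were recently obtained by Hotchkiss \cite{Hot26} for $d\geq5$, and by B\"ohning--Graf von Bothmer--Pirutka--Zhang \cite{BBPZ26} for $d=4$. The preprint \cite{Fia26} concerns hypersurfaces that are far from ruled; we have not been able to consult its full text. None of these results is used below.
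\end{remark}

\subsection{Quasilinear degenerations}

We follow the strategy of \cite{Kol95,CCJS23}: specialize to characteristic $p$, where the cotangent sheaf acquires positive subsheaves. The fibering genus does not increase under specialization. However, the fibers of the specialized fibration may all be singular, or even non-reduced. In \cite{CCJS23} this is excluded by Tate's genus change formula, which requires $p\geq 2g+3$. To reach a genus of order $p^2$, we have to allow such fibers.

Our special fibers are birational to hypersurfaces
\begin{equation}\label{eq:intro}
f(x,z)+c_1y_1^p+\cdots+c_my_m^p=0
\end{equation}
over a variety $Z$, where the coefficients $c_j$ do not involve $x$ or $y$. The variables $y_j$ are invisible to differentials, so they can be numerous without spoiling the positivity of Koll\'ar's forms. This gives Theorem \ref{thm:main} (2), with $Z$ a point. For Theorem \ref{thm:main} (1), we take $Z$ to be an intersection of many quadrics, using Mori's degeneration \cite{Mor75} for all of them at once. The canonical class of $Z$ then forces every fibration of small genus to be vertical over $Z$.

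Section \ref{sec:foliation} treats regular curves over imperfect fields by means of their foliations. Section \ref{sec:quasilinear} bounds the fibering genus of \eqref{eq:intro}, and Section \ref{sec:lift} constructs the degenerations.

\section{The foliation of a regular curve}\label{sec:foliation}

From now on, $\kk$ is an algebraically closed field of characteristic $p$. In this section, $F$ is a finitely generated field of transcendence degree $n\geq2$ over $\kk$, and $L$ is a fibration of $F$ with regular curve $C$ and genus $g$. Degrees on $C$ are taken over $L$, and differentials are taken over $\kk$.

\subsection{The quotient $C\to W$}

The curve $C$ is the generic fiber of a morphism of smooth $\kk$-varieties. Hence $\Omega_C$ is locally free of rank $n$, and $\det\Omega_C\cong\omega_{C/L}$ has degree $2g-2$.

Let $\cN\subset\Omega_C$ be the saturated subsheaf generated at the generic point by the forms $\dd a$ with $a\in L$. These forms are global sections of $\cN$. The annihilator $\cF\subset T_C$ of $\cN$ is the foliation by $L$-derivations. Its field of constants is $M=LF^p$, and
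\[
[F:M]=p^{\rho},\qquad \rho=\operatorname{rank}\cF=\dim_F\Omega_{F/L}\geq1.
\]
The extension $F/L$ is separable if and only if $\rho=1$. Let $W$ be the regular projective curve over $L$ with function field $M$, let $g'$ be its genus, and let $\pi\colon C\to W$ be the quotient map.

\begin{lemma}\label{lem:formula}
We have
\begin{equation}\label{eq:formula}
p(2g-2)=p^{\rho}(2g'-2)+(p-1)\deg\cN.
\end{equation}
\end{lemma}

\begin{proof}
For a purely inseparable morphism of height one between normal varieties over a perfect field, the relative canonical sheaf is the $(p-1)$-st power of the determinant of the associated foliation; see \cite[Corollary 3.4]{Eke87} and \cite[Proposition 2.10]{PW22}. Applying this after spreading out $\pi$, we get
\[
\omega_{C/L}\cong\pi^*\omega_{W/L}\otimes(\det\cF)^{p-1}.
\]
Now take degrees, using $\deg\pi=p^\rho$ and $\deg\cF=\deg\cN-(2g-2)$.
\end{proof}

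For $\rho=1$ this is a form of Tate's formula \cite{Tat52}, compare \cite{Sch09}.

\subsection{Non-reduced fibers}

The next lemma is known, see \cite[Corollary 10.2]{Tan21} and \cite{JW21}. We include a proof from \eqref{eq:formula}.

\begin{lemma}\label{lem:inseparable}
If $F/L$ is inseparable, then $2g\geq(p-1)(p-2)$.
\end{lemma}

\begin{proof}
Choose $a_1,\dots,a_h\in L$ forming a $p$-basis of $M$ over $F^p$, so that $h=n-\rho$. Let $\partial_1,\dots,\partial_h$ be the dual $F^p$-derivations of $M$. The forms $\dd a_i$ are a basis of $\cN$ at the generic point, and
\[
\dd a=\sum_{i=1}^h\partial_i(a)\,\dd a_i\qquad\text{for } a\in L.
\]
The image $\cN'\subset\cN$ of $\Omega_L\otimes_L\cO_C$ is a vector bundle of rank $h$. It defines a morphism from $C$ to the Grassmannian of $h$-dimensional quotients of $\Omega_L$. The affine coordinates of this morphism are of the form $\partial_i(a)\in M$, so it factors through $W$.

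We claim that this morphism is not constant. Otherwise $L$ is stable under all $\partial_i$. Write $a\in L$ as $\sum_\alpha u_\alpha^p\,a_1^{\alpha_1}\cdots a_h^{\alpha_h}$, with $u_\alpha\in F$ and $0\leq\alpha_i<p$. Applying the operators $\partial^\alpha$ and using descending induction on $|\alpha|$, we find $u_\alpha^p\in L$. Since $L$ is algebraically closed in $F$, we get $u_\alpha\in L$. Thus $L=L^p(a_1,\dots,a_h)$ and $n-1\leq h$, contradicting $\rho\geq2$.

It follows that $\det\cN'$ is the pull-back of a line bundle of positive degree on $W$. Hence $\deg\cN\geq\deg\cN'\geq p^\rho$, and \eqref{eq:formula} gives
\[
2g-2\geq p^{\rho-1}(p-3)\geq p(p-3).\qedhere
\]
\end{proof}

\subsection{Reduced fibers}

If $C$ is smooth over $L$, then $\cN$ is trivial. If $C$ has geometric cusps, then $\cN$ has positive degree, which can exceed $2g-2$. The following lemma bounds the resulting loss.

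\begin{lemma}\label{lem:separable}
Suppose that $F/L$ is separable. Let $A$ be a line bundle on $C$ with a non-zero map $A\to\Omega^j_C$ for some $j\geq1$. Then
\[
\deg A\leq\frac{2gp}{p-1}.
\]
\end{lemma}

\begin{proof}
Choose a basis $\dd a_1,\dots,\dd a_{n-1},\dd t$ of $\Omega_F$ with $a_i\in L$, and expand a generator of the image of $A$ in this basis. If some term involves $\dd t$, then wedging with suitable $\dd a_i$ gives a non-zero map $A\to\det\Omega_C$. In this case $\deg A\leq2g-2$.

Otherwise $A$ maps to $\bigwedge^j\cN$, and wedging with suitable $\dd a_i$ gives a non-zero map $A\to\det\cN$. By \eqref{eq:formula} with $\rho=1$,
\[
\deg A\leq\deg\cN=\frac{2p(g-g')}{p-1}\leq\frac{2gp}{p-1}.\qedhere
\]
\end{proof}

\section{Fibrations of quasilinear hypersurfaces}\label{sec:quasilinear}

\subsection{The defining equation}\label{ss:equation}

Fix integers $r\geq4$ and $s\geq0$, and variables $x=(x_1,\dots,x_r)$ and $z=(z_0,\dots,z_s)$. For a form $f\in\kk[x,z]$ of degree $d\geq2$, write
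\[
f_i=\frac{\partial f}{\partial x_i},\qquad f_{ij}=\frac{\partial^2f}{\partial x_i\partial x_j}.
\]
We call $f$ {\em admissible} if the matrix $(f_{ij})$ has rank at least $3$ at every point of $\PP^{r+s}$ where $f_1=\cdots=f_r=0$. In particular, some $f_i$ is then a non-zero polynomial.

\begin{lemma}\label{lem:admissible}
If $\binom{r-1}{2}>s$, then a general $f$ is admissible.
\end{lemma}

\begin{proof}
At a point with $z\neq0$, the values $f_i$ and $f_{ij}$ for $i\leq j$ are independent linear functions of $f$. Symmetric $r\times r$ matrices of rank at most $2$ have codimension $\binom{r-1}{2}$. So failure at this point imposes $r+\binom{r-1}2>r+s$ conditions on $f$.

At a point with $z=0$, say with $x_r\neq0$, use only the derivatives in $x_1,\dots,x_{r-1}$. Failure imposes at least $(r-1)+\binom{r-2}{2}>r-1$ conditions, and these points form a $\PP^{r-1}$. The statement follows by counting dimensions.
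\end{proof}

For the rest of this section, we fix the following data:
\begin{enumerate}
\item an admissible form $f$ of degree $d$;
\item a finitely generated field $E$ over $\kk$, and $E'=E(z_1,\dots,z_s)$;
\item elements $c_1,\dots,c_m\in E'$, with $m\geq1$, which are linearly independent over $(E')^p$.
\end{enumerate}
Set $z_0=1$, and let $F$ be the function field of the affine hypersurface over $E'$ given by
\begin{equation}\label{eq:quasilinear}
f(x,z)+\sum_{j=1}^mc_jy_j^p=0.
\end{equation}
The equation is irreducible. Indeed, it expresses $y_1^p$ as a function of the other variables which has a non-zero derivative in some $x_i$. The elements $x_1,\dots,x_r\in F$ are algebraically independent over $E'$, and we have
\[
\trdeg(F/\kk)=\trdeg(E/\kk)+r+s+m-1.
\]
We also put
\begin{equation}\label{eq:lambda}
\lambda:=d-r-s-1.
\end{equation}

The following lemma rests on the familiar fact that the rational points of a quasilinear hypersurface form a linear space; compare \cite{Tot08,Sch10}.

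\begin{lemma}\label{lem:rigid}
The extension $F/E'$ is separable. If $E'(x)\subset F_1\subset F$ and $F/F_1$ is separable, then $F_1=F$.
\end{lemma}

\begin{proof}
Choose $i$ with $f_i\neq0$. Then $x_i$ is separably algebraic over the field generated over $E'$ by the other variables, which proves the first statement. By Mac Lane's criterion, $c_1,\dots,c_m$ remain linearly independent over $F^p$.

Equation \eqref{eq:quasilinear} is a linear relation over $F^p$ among the elements $f,c_1,\dots,c_m$ of $F_1$. By the independence of the $c_j$, it is the only one up to a scalar. If $F/F_1$ is separable, then $F^p$ and $F_1$ are linearly disjoint over $F_1^p$, so the relation is defined over $F_1^p$. Hence $y_j\in F_1$ for all $j$.
\end{proof}

\subsection{Differential forms along a fibration}

Let $L$ be a fibration of $F$ containing $E$, with regular curve $C$. The functions $(x_1:\cdots:x_r:1:z_1:\cdots:z_s)$ define a morphism
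\[
\varphi\colon C\longrightarrow\PP^{r+s}_L.
\]
We now construct a variant of the forms of \cite{Kol95}. We check regularity directly on $C$, so no resolution of \eqref{eq:quasilinear} is needed.

\begin{lemma}\label{lem:forms}
There is a non-zero map $\varphi^*\cO(\lambda)\to\Omega^j_C$, where $j=\trdeg(E/\kk)+r+s-1$.
\end{lemma}

\begin{proof}
Let $\theta$ be a non-zero differential form of top degree on $E$, with $\theta=1$ if $E=\kk$. It is regular on $C$ because $E\subset L$. Choose $i$ with $f_i\neq0$, and set
\[
\eta=\frac{1}{f_i(x,z)}\,\theta\wedge\dd z_1\wedge\cdots\wedge\dd z_s\wedge\dd x_1\wedge\cdots\wedge\widehat{\dd x_i}\wedge\cdots\wedge\dd x_r.
\]
The space $\Omega_F$ is generated by $\Omega_E$ and the differentials of the variables, subject to one relation, in which $\dd x_i$ has coefficient $f_i$. Hence $\eta\neq0$. We show that $z_0^\lambda\mapsto\eta$ defines the required map.

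\smallskip\noindent
{\bf Step 1: Homogenization.} Let $\tau$ be a new variable. In $F(\tau)$, put $\hat x=\tau x$ and $\hat z=\tau z$, so that $\hat z_0=\tau$. Until the end of the proof, $f_i$ and $f_{ij}$ are evaluated at $(\hat x,\hat z)$. Set
\[
\Xi=\theta\wedge\dd\hat z_0\wedge\cdots\wedge\dd\hat z_s.
\]
Multiply \eqref{eq:quasilinear} by $\tau^d$ and differentiate. Since $\tau^dc_j\in E(\hat z)$ and $\dd(y_j^p)=0$, we obtain
\begin{equation}\label{eq:relation}
\sum_{i=1}^rf_i\,\dd\hat x_i\wedge\Xi=0.
\end{equation}

Let $V=F(\tau)^r$ with basis $e_1,\dots,e_r$, and let $v=\sum f_ie_i$. Define a linear map $\psi$ on $\bigwedge^{r-1}V$ by $\psi(e_I)=\dd\hat x_I\wedge\Xi$. By \eqref{eq:relation}, $\psi$ vanishes on $v\wedge\bigwedge^{r-2}V$. So there is a unique form $\hat\eta$ such that
\begin{equation}\label{eq:eta-hat}
\psi(\alpha)=\langle v\wedge\alpha\rangle\,\hat\eta\qquad\text{for all }\alpha\in\textstyle\bigwedge^{r-1}V,
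\end{equation}
where $\langle\,\cdot\,\rangle$ denotes the coefficient of $e_1\wedge\cdots\wedge e_r$. Taking for $\alpha$ the product of all $e_a$ with $a\neq i$, we find
\begin{equation}\label{eq:dehomogenize}
\hat\eta=\pm\,\tau^{-\lambda}\,\frac{\dd\tau}{\tau}\wedge\eta.
\end{equation}

Fix a closed point $P\in C$. Choose $u\in F^\times$ such that the entries of $(ux,uz)$ lie in $\cO_{C,P}$ and one of them is a unit. Then $z_0/u$ generates $\varphi^*\cO(1)$ at $P$, and we must show that $u^{-\lambda}\eta$ is regular at $P$. Write $\tau=u\tau'$, and let $(\cO,\fm)$ be the localization of $\cO_{C,P}[\tau']$ at the prime generated by $\fm_P$. This is a discrete valuation ring with
\[
\Omega_{\cO}=(\Omega_{C,P}\otimes\cO)\oplus\cO\,\dd\tau'.
\]
By \eqref{eq:dehomogenize}, the $\dd\tau'$-component of $\hat\eta$ is a unit times $u^{-\lambda}\eta$. It therefore suffices to show that $\hat\eta$ is regular over $\cO$.

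\smallskip\noindent
{\bf Step 2: Regularity.} The entries of $(\hat x,\hat z)$ lie in $\cO$, and they reduce to a point of $\PP^{r+s}$ modulo $\fm$. If some $f_i$ is a unit, then $\hat\eta$ is regular by \eqref{eq:eta-hat}.

Otherwise, by admissibility, the symmetric matrix $(f_{ij})$ has rank $h\geq3$ modulo $\fm$. It then has an invertible principal $h\times h$ minor, which we may assume to be the first one. The vectors
\[
\epsilon_a=\sum_{i=1}^rf_{ai}e_i\quad(1\leq a\leq h),\qquad e_{h+1},\dots,e_r
\]
form a basis of $\cO^r$. Let $b_1,\dots,b_r$ be the coordinates of $v$ in this basis. Since $f_i=\sum_{a\leq h}b_af_{ai}$ for $i\leq h$, we have
\[
(b_1,\dots,b_h)=(f_1,\dots,f_h)=\fm^\nu
\]
for some $\nu\geq1$. This ideal is non-zero, because $f_1$ is a non-zero polynomial and the entries of $(\hat x,\hat z)$ are algebraically independent over $\kk$.

Choose $a\leq h$ such that $b_a$ generates $\fm^\nu$, and let $\alpha$ be the product of the basis vectors other than $\epsilon_a$. Then $\langle v\wedge\alpha\rangle$ generates $\fm^\nu$, and
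\[
\psi(\alpha)=\pm\Big(\bigwedge_{a'\leq h,\ a'\neq a}\dd f_{a'}\Big)\wedge\dd\hat x_{h+1}\wedge\cdots\wedge\dd\hat x_r\wedge\Xi.
\]
The first product has at least two factors. For any $q,q'\in\fm^\nu$, we have $\dd q\wedge\dd q'\in\fm^{2\nu-1}\Omega^2_{\cO}$, as one sees by factoring out the $\nu$-th power of a uniformizer. Since $2\nu-1\geq\nu$, the form $\hat\eta$ is regular by \eqref{eq:eta-hat}.
\end{proof}

\subsection{The genus of a fibration}

\begin{proposition}\label{prop:vertical}
Suppose that $\lambda\geq p-2$. Then every fibration $L$ of $F$ containing $E$ has genus at least $(p-1)(p-2)/2$.
\end{proposition}

\begin{proof}
Suppose that $2g<(p-1)(p-2)$. Then $F/L$ is separable by Lemma \ref{lem:inseparable}. Let $\delta=\deg\varphi^*\cO(1)$. Lemmas \ref{lem:separable} and \ref{lem:forms} give
\begin{equation}\label{eq:delta}
(p-2)\delta\leq\lambda\delta\leq\frac{2gp}{p-1}<p(p-2),
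\end{equation}
so that $\delta<p$.

Put $F_1=L(x,z)$, which contains $E'(x)$. If $\delta=0$, then $F_1=L$. If $\delta>0$, then $[F:F_1]\leq\delta<p$. In both cases $F/F_1$ is separable, so $F_1=F$ by Lemma \ref{lem:rigid}. Thus $\delta>0$, and $\varphi$ is birational onto a curve of degree $\delta$.

This curve is geometrically integral and $L$ is infinite. A general linear projection therefore maps it birationally onto a plane curve, and
\[
2g\leq(\delta-1)(\delta-2)\leq(\delta-1)(p-3).
\]
Since $\delta<p$, we have $(\delta-1)p/(p-1)<\delta$. Hence $2gp/(p-1)<(p-3)\delta$, which contradicts \eqref{eq:delta}.
\end{proof}

\begin{thm}\label{thm:char-p}
Suppose that $\lambda\geq p-2$. Suppose also that either $E=\kk$, or $E$ is the function field of a smooth projective variety $Z\subset\PP^N_\kk$ with $\omega_Z\cong\cO_Z(\mu)$ and $\mu\geq p(p-2)$. Then
\[
\fg(F)\geq\frac{(p-1)(p-2)}{2}.
\]
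\end{thm}

\begin{proof}
The case $E=\kk$ is Proposition \ref{prop:vertical}. In the other case, let $L$ be a fibration with $2g<(p-1)(p-2)$. By Lemma \ref{lem:inseparable}, $F/L$ is separable.

The inclusion $E\subset F$ defines a $\kk$-morphism $\gamma\colon C\to Z$. Since $F/E$ is separable by Lemma \ref{lem:rigid}, the map $\gamma^*\omega_Z\to\Omega_C^{\dim Z}$ is non-zero. Lemma \ref{lem:separable} gives
\[
\mu\deg\gamma^*\cO_Z(1)\leq\frac{2gp}{p-1}<p(p-2).
\]
So the globally generated line bundle $\gamma^*\cO_Z(1)$ has degree zero, and is trivial. The ratios of the coordinates of $\PP^N$ then lie in $H^0(C,\cO_C)=L$. Thus $E\subset L$, contradicting Proposition \ref{prop:vertical}.
\end{proof}

\begin{remark}\label{rem:sharp}
If $m\geq2$, fixing all variables except $y_1$ and $y_2$ fibers \eqref{eq:quasilinear} in non-reduced plane curves of degree $p$. So the bound of Theorem \ref{thm:char-p} is attained. In Section \ref{ss:quadrics} the variables $y_j$ stand for quadrics, which forces $2p<d$. This is the origin of the constant $\frac18$.
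\end{remark}

\section{Returning to characteristic zero}\label{sec:lift}

In this section, $\kk=\overline{\mathbb{F}}_p$, $R$ is its ring of Witt vectors, and $K$ is the fraction field of $R$. A tilde denotes a lift of a form from $\kk$ to $R$.

\subsection{Specializing the fibering genus}\label{ss:specialize}

The following is a version of the specialization theorem of \cite[Section 3]{CCJS23}. As our models are not proper, we give the proof. We use the theory of regular models of curves from \cite[Chapters 8 and 9]{Liu02}.

\begin{lemma}\label{lem:specialize}
Let $\cX$ be an $R$-scheme of finite type whose generic fiber is geometrically integral of dimension $n$. Let $\xi$ be a generic point of the special fiber at which $\cX$ is smooth over $R$, and let $F$ be its residue field. Then $\fg(\cX_{\overline K})\geq\fg(F)$.
\end{lemma}

\begin{proof}
Take a fibration of $\cX_{\overline K}$ of genus $g$. Replacing $R$ by its integral closure in a finite extension of $K$ changes neither the hypotheses nor $F$. So we may assume that the fibration is given by a subfield $\mathbf L\subset K(\cX)$.

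The local ring at $\xi$ defines a discrete valuation $v$ of $K(\cX)$ with residue field $F$. Let $S$ be the valuation ring of $v|_{\mathbf L}$, with residue field $L_0$. The inequalities $\trdeg(F/L_0)\leq1$ and $\trdeg(L_0/\kk)\leq n-1$ are equalities, since $\trdeg(F/\kk)=n$. Hence the algebraic closure $L$ of $L_0$ in $F$ is a fibration of $F$. We show that its genus $g_0$ is at most $g$, and we may assume that $g_0\geq1$.

The discrete valuation ring $S$ has characteristic zero, so it is excellent. Let $\cC$ be a relatively minimal regular projective model over $S$ of the curve $K(\cX)/\mathbf L$. If $v$ were centered at a closed point of $\cC$, it would be extracted by finitely many blow-ups of closed points, giving $g_0=0$. So $F$ is the function field of a component $\Gamma$ of the special fiber. By normalization and adjunction,
\[
0\leq2g_0-2\leq[L:L_0](2g_0-2)\leq K_{\cC/S}\cdot\Gamma+\Gamma^2\leq K_{\cC/S}\cdot\Gamma.
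\]
If the special fiber is reducible, then each component has negative self-intersection. By relative minimality, each component then has non-negative intersection with $K_{\cC/S}$. The whole fiber has intersection $2g-2$ with $K_{\cC/S}$. Whether or not it is reducible, we conclude that $K_{\cC/S}\cdot\Gamma\leq2g-2$.
\end{proof}

We pass from $K$ to $\CC$ as follows. Let $\Psi$ be a form of degree $d$ in $n+2$ variables over $R$, and let $a\geq1$. Choose a form $H$ of degree $d$ over $R$ whose coefficients are algebraically independent over the field generated by those of $\Psi$. This is possible because $R$ is uncountable. The coefficients of
\begin{equation}\label{eq:generic}
\Psi+p^aH
\end{equation}
are algebraically independent over $\QQ$. Since $\overline K$ has the cardinality of the continuum, there is an isomorphism $\overline K\cong\CC$ which takes \eqref{eq:generic} to the equation of $X$. Thus we may compute $\fg(X)$ using \eqref{eq:generic}.

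\subsection{Monomial coefficients}

\begin{proposition}\label{prop:monomial}
Let $r\geq4$ and $s\geq0$ satisfy
\[
\binom{r-1}{2}>s,\qquad r+s\leq d-p+1,\qquad m:=n+1-r-s\geq1.
\]
Suppose that there are at least $m$ monomials in $z_1,\dots,z_s$ of degree at most $d-p$ with all exponents less than $p$. Then $\fg(X)\geq(p-1)(p-2)/2$.
\end{proposition}

\begin{proof}
Let $c_1,\dots,c_m$ be distinct monomials as in the statement. They are linearly independent over $\kk(z_1,\dots,z_s)^p$. Let $f$ be an admissible form of degree $d$, given by Lemma \ref{lem:admissible}. In the $n+2$ variables $x,z,y$, put
\[
\Psi=\tilde f(x,z)+\sum_{j=1}^mz_0^{\,d-p-\deg c_j}c_j\,y_j^p.
\]
Let $\cX$ be the chart $z_0=1$ of the hypersurface $\Psi+pH=0$. Its special fiber has a component with function field $F$ as in \eqref{eq:quasilinear}, where $E=\kk$. Since some $f_i$ is non-zero in $F$, the scheme $\cX$ is smooth over $R$ at the generic point of this component. Finally, $\lambda=d-r-s-1\geq p-2$. The statement follows from Theorem \ref{thm:char-p} and Lemma \ref{lem:specialize}.
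\end{proof}

\subsection{Intersections of quadrics}\label{ss:quadrics}

For large $n$ there are too few monomials, and we use instead the coordinate functions on a variety of general type.

\begin{lemma}\label{lem:quadrics}
Let $1\leq e<N<p^e$. There is a smooth complete intersection $Z\subset\PP^N_\kk$ of $N-e$ quadrics such that $w_0\neq0$ on $Z$, and the functions $w_j/w_0$ for $0\leq j\leq N$ are linearly independent over $\kk(Z)^p$. Here $w_0,\dots,w_N$ are the coordinates of $\PP^N$.
\end{lemma}

\begin{proof}
Set $w_0=1$, and let $o$ be the origin of this chart. Let $U$ be the space of $(N-e)$-tuples of quadrics through $o$ whose Jacobian with respect to $w_{e+1},\dots,w_N$ is invertible at $o$. It is an open subset of a vector space. For a tuple in $U$, the functions $w_1,\dots,w_e$ are local coordinates at $o$ on its zero scheme $Z$. Let $\partial_1,\dots,\partial_e$ be the dual derivations. The entries of the matrix
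\begin{equation}\label{eq:wronskian}
\big(\partial^\alpha w_j(o)\big),\qquad\alpha\in\{0,\dots,p-1\}^e,\quad0\leq j\leq N,
\end{equation}
are regular functions on $U$.

List the monomials in $w_1,\dots,w_e$ with all exponents less than $p$ by increasing degree, as $\mu_0=1$, $\mu_1=w_1,\dots,\mu_e=w_e$, $\mu_{e+1},\dots$. For $e<j\leq N$, write $\mu_j=\mu_{j'}w_i$ with $1\leq j'<j$ and $1\leq i\leq e$. The quadrics $w_0w_j-w_{j'}w_i$ form a tuple in $U$, and $w_j=\mu_j$ on its zero scheme near $o$. For this tuple, \eqref{eq:wronskian} has rank $N+1$. The same then holds for a general tuple in $U$.

By Bertini's theorem and the homogeneity of $\PP^N$, a general tuple in $U$ defines a smooth connected complete intersection. The operators $\partial^\alpha$ are linear over $\kk(Z)^p$, so the independence follows.
\end{proof}

\begin{proposition}\label{prop:large-n}
If $d\geq2p+1$ and $n\geq p^2+3$, then $\fg(X)\geq(p-1)(p-2)/2$.
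\end{proposition}

\begin{proof}
Put $N=n-3\geq p^2$, and define $e\geq3$ by $p^{e-1}\leq N<p^e$. Let $m=N-e$, and let $Z$ be the intersection of quadrics $G_1,\dots,G_m$ given by Lemma \ref{lem:quadrics}. Then $\omega_Z\cong\cO_Z(\mu)$ with
\[
\mu=N-2e-1\geq p^{e-1}-2e-1\geq p^2-7\geq p(p-2).
\]
Let $f(x_1,\dots,x_4,w_0)$ be an admissible form of degree $d$, for $r=4$, $s=0$ and $z_0=w_0$. In the $n+2$ variables $x_1,\dots,x_4,w_0,\dots,w_N$, put
\[
\Psi=p^p\,\tilde f(x,w_0)+\sum_{j=1}^mw_0^{\,d-2p-1}w_j\,\tilde G_j(w)^p.
\]
Set $w_0=1$, introduce variables $y_1,\dots,y_m$, and define an affine $R$-scheme $\cX$ by
\begin{equation}\label{eq:model}
\begin{split}
&\tilde G_j(w)=p\,y_j\qquad(1\leq j\leq m),\\
&\tilde f(x,1)+\sum_{j=1}^mw_jy_j^p+pH(x,w)=0.
\end{split}
\end{equation}
Eliminating the $y_j$ identifies $\cX_K$ with the chart $w_0=1$ of the hypersurface $\Psi+p^{p+1}H=0$.

The special fiber of $\cX$ has a component dominating $Z$. Its function field is the field $F$ of \eqref{eq:quasilinear}, with $E=\kk(Z)$ and $c_j=w_j$. At the generic point of this component, the equations \eqref{eq:model} have independent differentials, because $Z$ is a smooth complete intersection and some $f_i$ is non-zero. So $\cX$ is smooth over $R$ there. Finally, $\lambda=d-5\geq p-2$. The statement follows from Theorem \ref{thm:char-p} and Lemma \ref{lem:specialize}.
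\end{proof}

\subsection{The remaining dimensions}\label{ss:proof}

In small dimensions, the classical argument with the canonical bundle suffices.

\begin{lemma}\label{lem:small-n}
If $n\leq d-p$, then $\fg(X)\geq(p-1)(p-2)/2$.
\end{lemma}

\begin{proof}
We have $\omega_X\cong\cO_X(\ell)$ with $\ell=d-n-2\geq p-2$. Let $C$ be the curve of a fibration $L$ of $\CC(X)$, of genus $g$. It maps birationally onto a curve in $\PP^{n+1}_L$, of some degree $\delta$. Pulling back $n$-forms gives a non-zero map $\omega_X|_C\to\omega_{C/L}$, so that
\[
\ell\delta\leq2g-2\leq\delta(\delta-3).
\]
Hence $\delta\geq\ell+3$, and $2g-2\geq\ell(\ell+3)\geq p(p-3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:small-n}, we may assume that $n>d-p$.

Suppose that (2) holds. Put $s=\lceil\log_2n\rceil\geq1$ and $r=s+3$. Then $\binom{r-1}{2}>s$ and $r+s=2s+3\leq d-p+1$. Also $m=n-2s-2$ satisfies $1\leq m\leq2^s$. The $2^s$ squarefree monomials in $z_1,\dots,z_s$ have degree at most $s\leq d-p$, so Proposition \ref{prop:monomial} applies.

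Suppose that (1) holds, so that $d-p\geq p+1$. By Proposition \ref{prop:large-n}, it remains to treat
\[
p+2\leq n\leq p^2+2.
\]
We again apply Proposition \ref{prop:monomial}.

\smallskip\noindent
{\bf Case 1: $p=5$.} Take $(r,s)=(4,2)$. Then $r+s=6\leq d-p+1$ and $2\leq m\leq22$. There are exactly $22$ monomials in two variables with exponents at most $4$ and degree at most $6$.

\smallskip\noindent
{\bf Case 2: $p\geq7$.} Take $(r,s)=(5,3)$. Then $r+s=8\leq d-p+1$ and $2\leq m\leq p^2-5$. There are $\binom{p+2}{3}\geq p^2$ monomials in three variables of degree at most $p-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
The upper bounds are \eqref{eq:upper}. By the prime number theorem, the largest prime not exceeding $t$ is $(1-o(1))t$. For (1), apply Theorem \ref{thm:main} (1) to the largest prime $p\leq(d-1)/2$. For (2), apply Theorem \ref{thm:main} (2) to the largest prime $p\leq d-2\lceil\log_2n\rceil-2$. For (3), take $p=5$ in Theorem \ref{thm:main} (1).
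\end{proof}

\end{document}
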